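# Limit distribution of the supremum error in multiple isotonic regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of the supremum error of the max-min block estimator $\hat f_n$ of a coordinatewise nondecreasing regression function $f_0$ on $[0,1]^d$, in every dimension $d$. Let $M_n$ be the supremum of $|\hat f_n-f_0|$, divided by its pointwise scale, over an interior rectangle on which $f_0$ has positive Hölder continuous partial derivatives. We show that
$$\mathbb P\big(d\log n\,(M_n/\mu_n-1)\le t\big)\to\exp(-Je^{-t}),$$
where $J$ is an explicit integral and $\mu_n\asymp(\log n)^{1/(d+2)}$ depends only on $n$ and $d$. The result covers lattice and random designs, and heteroscedastic errors with more than $d+2$ moments. It extends the univariate theorem of Durot, Kulikov and Lopuhaä, and it yields simultaneous confidence bands with asymptotically exact coverage.

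The leading constant of $\mu_n$ is given by a variational problem. We solve this problem for $d\le2$ and show that the resulting formula fails for every $d\ge3$. The proof of the limit law uses no exact tail expansion: convexity and self-similarity upgrade a logarithmic large deviation estimate to the tail regularity that a Gumbel limit requires.

## 1. Introduction

### 1.1. Overview

The pointwise limit law of an isotonic estimator of one variable has been known since [PR69, Bru70]. Simultaneous inference requires the law of the largest error, and this remained open until the work of Durot, Kulikov and Lopuhaä [DKL12]. For univariate regression with equispaced design and error variance $\sigma^2$, their theorem states that on an interior interval $I$,
$$\mathbb P\bigg(\log n\bigg\{\Big(\frac n{\log n}\Big)^{1/3}\sup_{x\in I}\frac{|\hat f_n(x)-f_0(x)|}{(2\sigma^2f_0'(x))^{1/3}}-\tilde\mu_n\bigg\}\le t\bigg)\to\exp(-e^{-t}),\tag{1.1}$$
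with an explicit sequence $\tilde\mu_n\to1$. Their proof passes to the inverse of $\hat f_n$, which is approximated by the location of the maximum of Brownian motion minus a parabola. It then uses the exact tail expansion of [Gro89] and the extreme value theory of [HL98] for that location. These tools are specific to one dimension.

This paper treats the same question for several covariates. We observe
$$Y_i=f_0(X_i)+\xi_i,\qquad i=1,\dots,n,$$
where $X_i\in[0,1]^d$ and $f_0$ is nondecreasing in each coordinate. Write $\bar Y_B$ for the average of the $Y_i$ with $X_i\in B$. The max-min block estimator of Fokianos, Leucht and Neumann [FLN20] is
$$\hat f_n(x)=\max_{a\le x}\ \min_{b\ge x}\ \bar Y_{[a,b]},\tag{1.2}$$
where $a,b\in[0,1]^d$ and blocks without design points are omitted. For $d=1$ it agrees with isotonic least squares at the design points.

Risk bounds for (1.2) are given in [FLN20, DZ20]. Han and Zhang [HZ20] found its limit law at a fixed point, and Deng, Han and Zhang [DHZ21] used block estimators to construct asymptotically exact pointwise confidence intervals. For simultaneous inference, Datta, Mukherjee and Sen [DMS24] extended the multiscale bands of Dümbgen [Düm03] to the multivariate white noise model. Their bands have at least the nominal coverage for every monotone function, and exactly the nominal coverage for constant functions. To our knowledge, no counterpart of (1.1) has been obtained for an isotonic estimator in any dimension $d\ge2$.

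Our main result, Theorem 1, gives such a counterpart for every $d$. With $M_n$ the standardized supremum error of (1.2),
$$\mathbb P\big(d\log n\,(M_n/\mu_n-1)\le t\big)\to\exp(-Je^{-t}).\tag{1.3}$$
The unknown model enters the limit only through the explicit number $J$. The centering $\mu_n$ is a quantile in a fixed reference model and can be simulated. This gives asymptotically exact confidence bands (Corollary 1).

The first-order size of the error shows a change of behavior with the dimension. It is governed by a constant $c_d$, which equals $1/(d+2)!$ for $d\le2$ and is strictly smaller for $d\ge3$ (Theorem 2). In the plane, with uniform design and constant variance, we obtain
$$\Big(\frac n{\log n}\Big)^{1/4}\sup_{x\in I}\frac{|\hat f_n(x)-f_0(x)|}{(\sigma^2\,\partial_1f_0(x)\,\partial_2f_0(x))^{1/4}}\to12^{1/4}\quad\text{in probability.}\tag{1.4}$$

The main difficulty in proving (1.3) is that the limit field is a sup-inf of Brownian sheet averages, for which no tail expansion is known. We determine the ratios of tail probabilities at nearby levels directly, and this is enough for a Gumbel limit.

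Several ingredients come from earlier work. We localize the blocks by fixing one corner and comparing drift with noise, and we use the scaling of the limit field, both as in [HZ20]. Exponential changes of measure are a familiar tool for maxima of random fields; see [NSY08]. We also use the classical fact that convergence of convex functions controls their difference quotients.

Section 2 states the limit theory and Section 3 constructs the bands. Section 4 outlines the proofs, and Section 5 discusses the scope of the results. Sections 6–8 contain the proofs, and Section 9 states the published results that they use.

### 1.2. Notation

Inequalities and products of vectors are coordinatewise, and $a<b$ means $a_k<b_k$ for all $k$. We write $\mathbf 1=(1,\dots,1)$ and
$$\ell(x)=x_1+\dots+x_d,\qquad \omega=n^{-1/(d+2)}.$$
Rectangles and cubes have sides parallel to the axes, and neighborhoods are taken in the maximum norm. A set $B$ has volume $|B|$, has indicator $1_B$, and contains $N(B)$ design points. The norm of $L^2(\mathbb R^d)$ is $\|\cdot\|_2$, and $g\in L^2(\mathbb R^d)$ is identified with the set function $B\mapsto\int_Bg$. Standard white noise on $\mathbb R^d$ is denoted by $W$, in a version for which $W([a,b])$ is continuous in $(a,b)$. Positive constants $c,C$ without indices may change from line to line.

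## 2. Limit distribution theory

### 2.1. Assumptions

Fix a compact rectangle $I$ with nonempty interior and an open set $U$ with $I\subset U\subset(0,1)^d$. All Hölder exponents below are arbitrary positive numbers.

**Assumption A.** The function $f_0$ is coordinatewise nondecreasing on $[0,1]^d$. On $U$ its partial derivatives exist, are Hölder continuous, and are bounded away from zero.

**Assumption B.** There are $\kappa>0$ and a density $\pi$ on $[0,1]^d$, bounded away from $0$ and $\infty$ and Hölder continuous on $U$, such that with probability tending to one,
$$\bigg|\frac{N(B)}{n\int_B\pi}-1\bigg|\le n^{-\kappa}\tag{2.1}$$
for every rectangle $B\subset[0,1]^d$ with all sides at least $n^{-\kappa}\omega$. Each face of $B$ may be included or omitted.

**Assumption C.** Given the design, the errors are independent with mean zero and variances $\sigma^2(X_i)$, and $\mathbb E|\xi_i|^q\le C$ for some $q>d+2$. On $U$ the function $\sigma$ is Hölder continuous and bounded away from zero.

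Assumption B holds for a regular lattice with about $n^{\beta_k}$ points in direction $k$ whenever $\min_k\beta_k>1/(d+2)$, and in particular for the balanced lattice. It also holds for i.i.d. design points with a density $\pi$ as above. To see this, take $\kappa$ small, apply Bernstein's inequality to the cells of a grid of mesh about $n^{-3\kappa}\omega$, and approximate $B$ by cells from inside and outside.

Assumption C allows binary responses. An example is $Y_i=1\{T_i\le X_i\}$ with i.i.d. vectors $T_i$ independent of the design, for which $f_0$ is the distribution function of $T_i$.

### 2.2. The Gumbel limit

Define
$$K(x)=\bigg(\frac{\sigma^2(x)}{\pi(x)}\prod_{k=1}^d\partial_kf_0(x)\bigg)^{1/(d+2)},\qquad J=\int_I\frac{\pi K^2}{\sigma^2},\qquad M_n=\sup_{x\in I}\frac{|\hat f_n(x)-f_0(x)|}{\omega K(x)}.\tag{2.2}$$
The *reference model* has $f_0=\ell$, i.i.d. uniform design, standard normal errors and $I=[1/4,3/4]^d$, so that $K\equiv1$ and $J=2^{-d}$. Let $M_n^0$ denote $M_n$ in this model, and let $\mu_n$ be its $\exp(-2^{-d})$-quantile.

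For a set function $\nu$ on rectangles, put
$$Z_\nu(x)=\sup_{a<x}\ \inf_{b>x}\ \bigg\{\ell\Big(\frac{a+b}2-x\Big)+\frac{\nu([a,b])}{|[a,b]|}\bigg\},\qquad x\in\mathbb R^d.\tag{2.3}$$
The field $Z=Z_W$ is stationary. Up to a constant factor, $Z(0)$ is the pointwise limit in [HZ20]. Set
$$c^\pm=\inf\big\{\tfrac12\|g\|_2^2:\ \pm Z_g(0)\ge1\big\},\qquad c_d=\min(c^+,c^-).\tag{2.4}$$

**Theorem 1.** *Under Assumptions A–C, for every $t\in\mathbb R$,*
$$\lim_{n\to\infty}\mathbb P\big(d\log n\,(M_n/\mu_n-1)\le t\big)=\exp(-Je^{-t}).$$
*Moreover,*
$$\mu_n=(1+o(1))\Big(\frac{d\log n}{(d+2)\,c_d}\Big)^{1/(d+2)}.$$

*Proof.* See Section 6. ∎

**Remark 1.**

1. The same limit holds for the min-max block estimator. It is obtained from (1.2) by the reflection $(X,Y)\mapsto(\mathbf 1-X,-Y)$.
2. The moment threshold $d+2$ cannot be lowered. For each $q<d+2$ there are i.i.d. errors with finite $q$-th moment for which $M_n$ exceeds a positive power of $n$ with probability tending to one. See Section 8.3.
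3. For $d=1$, Theorems 1 and 2 give the normalization in (1.1) under $q>3$ moments, where [DKL12] assumes four. That paper also gives the centering in closed form and allows $I$ to approach the boundary.

### 2.3. The leading constant

**Theorem 2.** *For every $d\ge1$,*
$$\frac12\Big(\frac2{d+2}\Big)^{d+2}\le c_d=c^-\le c^+\le\frac1{(d+2)!}.$$
*If $d\le2$, then $c^-=c^+=1/(d+2)!$. If $d\ge3$, then $c^+<1/(d+2)!$.*

*Proof.* See Section 7. ∎

The value $c_2=1/24$ gives (1.4). The number $1/(d+2)!$ is half the squared norm of $(1-\ell)_+$ on the positive orthant, which is the kernel used in [DMS24]. This is the smallest nonnegative function that can be added to $\ell$ to raise its value at the origin by one while preserving monotonicity. For $d\le2$, an extreme error of the estimator costs exactly as much as this perturbation. For $d\ge3$, a cheaper noise pattern produces the same error.

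## 3. Simultaneous confidence bands

Fix $\alpha\in(0,1)$. Given estimators $\hat K$ and $\hat J$, let $\hat u_n$ be the quantile of $M_n^0$ at level $(1-\alpha)^{2^{-d}/\hat J}$. Computing it does not require the value of $c_d$.

One choice of estimators is as follows. Let $B_x=[x,x+\omega^{1/2}\mathbf 1]$, let $e_k$ be the $k$-th unit vector, and put
$$\widehat{\partial_kf_0}(x)=\frac{\hat f_n(x+\omega^{1/2}e_k)-\hat f_n(x)}{\omega^{1/2}},\quad \hat\pi(x)=\frac{N(B_x)}{n|B_x|},\quad \hat\sigma^2(x)=\frac{\sum_{X_i\in B_x}(Y_i-\hat f_n(X_i))^2}{N(B_x)}.\tag{3.1}$$

**Corollary 1.** *Suppose that Assumptions A–C hold, that $\sup_I|\hat K/K-1|=o_{\mathbb P}(1/\log n)$, and that $\hat J\to J$ in probability. Then*
$$\mathbb P\big(|\hat f_n(x)-f_0(x)|\le\omega\hat K(x)\,\hat u_n\ \text{ for all }x\in I\big)\to1-\alpha.$$
*The conditions on $\hat K$ and $\hat J$ hold when (3.1) is substituted into (2.2).*

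*Proof.* See Section 8.2. ∎

## 4. Outline of the proofs

Write
$$p^\pm(r,u)=\mathbb P\Big(\sup_{[0,r]^d}\pm Z>u\Big),\qquad p(r,u)=\mathbb P\Big(\sup_{[0,r]^d}|Z|>u\Big),\qquad \beta(u)=(d+2)c_d\,u^{d+1}.$$
The proof of Theorem 1 has four parts.

(a) *Thin blocks.* The functional (2.3) involves blocks of arbitrarily small volume. We require the upper corner to satisfy $b\ge x+\eta\mathbf 1$. The resulting functional is squeezed between the original one at $x$ and at $x+\eta\mathbf 1$, up to $d\eta$. This loses almost nothing for a supremum over $x$, so no lower bound on the sides of the optimal block is needed.

(b) *Logarithmic tails.* Self-similarity and Schilder's theorem give $\log p(r,u)\sim-c_du^{d+2}$ for $r=O(u)$. They also show that two well separated exceedances are much rarer than one.

(c) *Tail regularity.* A Gumbel limit requires $p(r,u-t/\beta(u))/p(r,u)\approx e^t$, which does not follow from (b) alone. Suppose for a moment that all relevant blocks lay in a cube $R$ of side $O(u)$. Lowering the level by $\delta$ would then be the same as adding $\delta1_R$ to the noise. By the Cameron–Martin formula, $\log p^+(r,u-\delta)+\delta^2|R|/2$ would be convex in $\delta$, and (b) would determine its slope at every smaller scale.

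Long thin blocks do leave $R$, and they receive only part of the shift. However, they have a large drift, so the missing part is dominated by a small change in the slope of $\ell$. By self-similarity, this amounts to a change of level that is a small fraction of $\delta$.

(d) *Poisson approximation.* We couple the errors with one white noise and divide $I$ into cubes of side $Lu$ in local units. Packing and covering give upper and lower bounds for the distribution function of $M_n$, and these agree as $L\to\infty$.

For Theorem 2, lower bounds come from averaging the block constraints, and upper bounds come from explicit test functions.

## 5. Discussion and final remarks

The band in Corollary 1 has exact asymptotic coverage at each model satisfying Assumptions A–C. Unlike the bands of [DMS24], it carries no guarantee over all monotone functions, and it uses estimated derivatives.

We do not obtain an expansion of $\mu_n$ beyond its first term, the value of $c_d$ for $d\ge3$, or a rate of convergence in Theorem 1. The argument relies on the white noise limit of rectangle averages, and it does not cover the least squares estimator for $d\ge2$.

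## 6. Proof of Theorem 1

We use the inequalities $0<c_d=c^-\le c^+<\infty$ from Theorem 2, whose proof is independent of this section. Since block averages of $W$ are continuous in the corners and $Z+\ell$ is coordinatewise nondecreasing, suprema of $\pm Z$ over cubes are measurable.

### 6.1. Localizing the limit field

For $0<\eta\le m\le\infty$, define
$$V^{\eta,m}_\nu(x)=\sup_{x-m\mathbf 1\le a\le x}\ \inf_{x+\eta\mathbf 1\le b\le x+m\mathbf 1}\bigg\{\ell\Big(\frac{a+b}2-x\Big)+\frac{\nu([a,b])}{|[a,b]|}\bigg\}.$$
Let $\|\nu\|_{\eta,Q}$ be the supremum of $|\nu(B)|/|B|$ over closed bounded rectangles $B$ that meet $Q$ and have all sides at least $\eta$.

**Lemma 1.** *For all $x$,*
$$Z_\nu(x)\le V_\nu^{\eta,\infty}(x)\le Z_\nu(x+\eta\mathbf 1)+d\eta.\tag{6.1}$$
*If $\|\nu\|_{\eta,Q}\le H$ and $m\ge4H+\eta$, then $V_\nu^{\eta,m}=V_\nu^{\eta,\infty}$ on $Q$.*

**Lemma 2.** *There is $C_0=C_0(d)$ such that for every cube $Q$ of side $r$, every rectangle $G$ and every $t>0$,*
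$$\mathbb P\big(\|W\|_{\eta,Q}>\eta^{-d/2}(C_0+t)\big)\le(1+r/\eta)^de^{-t^2/2},$$
$$\mathbb P\Big(\sup_{B\subset G}|W(B)|>|G|^{1/2}(C_0+t)\Big)\le e^{-t^2/2},$$
*where $B$ ranges over rectangles.*

*Proofs.* See Section 8.1. ∎

### 6.2. Logarithmic tail asymptotics

**Proposition 1.** *There is $m_0=m_0(d)$ such that for each fixed $L$, the following hold as $u\to\infty$, uniformly in $0\le r\le Lu$.*

1. *$\log p^\pm(r,u)=-(c^\pm+o(1))u^{d+2}$.*
2. *$p(r,u)=(1+o(1))\big(p^+(r,u)+p^-(r,u)\big)$.*
3. *For a cube $Q$ of side $r$, we have $\{\sup_Q\pm Z>u\}\subset E_Q^\pm\cup F_Q$, where $E_Q^\pm$ is determined by $W$ on the $m_0u$-neighborhood of $Q$ and, for large $u$,*
$$\mathbb P(E_Q^\pm)\le\exp(-\tfrac34c^\pm u^{d+2}),\qquad\mathbb P(F_Q)\le\exp(-2c^+u^{d+2}).$$

The case $r=0$ sharpens the sub-Gaussian tail bound for $Z(0)$ given in [HZ20].

*Proof.* Put $\tau=u^{-(d+2)/2}$. By the scaling of white noise, $u^{-1}Z(u\,\cdot)$ has the law of $Z_{\tau W}$. Similarly, $g_v=v\,g(\cdot/v)$ satisfies $Z_{g_v}(0)=vZ_g(0)$ and $\|g_v\|_2^2=v^{d+2}\|g\|_2^2$. Together with translation invariance, this gives
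$$\inf\{\tfrac12\|g\|_2^2:\pm Z_g(x)\ge v\}=c^\pm v^{d+2},\qquad x\in\mathbb R^d,\ v>0.\tag{6.2}$$

Fix $\eta\in(0,1/(2d))$ with $(1-2d\eta)^{d+2}>3/4$ and $(1+3d\eta)^{d+2}<2$. Define $H$ by $H^2\eta^d/2=3c^+$, and put
$$m=4H+\eta,\qquad V_\nu=V_\nu^{\eta,m},\qquad Q'=[-\eta,r/u]^d,\qquad S^\pm(\nu)=\sup_{Q'}\pm V_\nu.$$
By Lemma 2, the event $F=\{\|\tau W\|_{\eta,Q'}>H\}$ has probability at most $\exp(-2c^+u^{d+2})$ for large $u$. By Lemma 1, $V_{\tau W}=V_{\tau W}^{\eta,\infty}$ on $Q'$ outside $F$. The Cauchy–Schwarz inequality and Lemma 1 also give
$$V_g=V_g^{\eta,\infty}\quad\text{whenever }\tfrac12\|g\|_2^2\le3c^+.\tag{6.3}$$
The functionals $V_\nu(x)$ and $S^\pm(\nu)$ involve only rectangles of volume at least $\eta^d$ in a fixed compact cube. They are therefore continuous in the topology of Lemma 4.

**(Step 1: upper bounds).** By (6.1),
$$\Big\{\sup_{[0,r/u]^d}\pm Z_{\tau W}>1\Big\}\subset E^\pm\cup F,\qquad E^\pm=\{S^\pm(\tau W)\ge1-d\eta\}.$$
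These events increase with $r$, so we may take $r=Lu$ when bounding their probabilities.

Suppose that $S^\pm(g)\ge1-d\eta$. Either $\frac12\|g\|_2^2>3c^+$, or (6.1) and (6.3) give $\sup_x\pm Z_g(x)\ge1-2d\eta$. In both cases, by (6.2),
$$\tfrac12\|g\|_2^2\ge c^\pm(1-2d\eta)^{d+2}.$$
If $S^+(g)$ and $S^-(g)$ are both at least $1-d\eta$, then so are $S^+(\max(g,0))$ and $S^-(\min(g,0))$, by monotonicity in $g$. The two lower bounds then add. Lemma 4 gives
$$\limsup\tau^2\log\mathbb P(E^\pm)\le-c^\pm(1-2d\eta)^{d+2},\qquad\limsup\tau^2\log\mathbb P(E^+\cap E^-)\le-\tfrac34(c^++c^-).\tag{6.4}$$
For one fixed $\eta$ depending only on $d$, this proves (3) with $m_0=m+\eta$. Letting $\eta\downarrow0$ gives the upper bound in (1).

**(Step 2: lower bound).** By (6.2), there is $g$ with $\pm Z_g(0)\ge1+2d\eta$ and $\frac12\|g\|_2^2\le c^\pm(1+3d\eta)^{d+2}<2c^+$. We apply (6.1) and (6.3).

For the plus sign, $g$ lies in the open set $\{\nu:V_\nu(0)>1+d\eta\}$. If $\tau W$ lies in this set and $F$ does not occur, then $Z_{\tau W}(\eta\mathbf 1)>1$.

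For the minus sign, $g$ lies in the open set $\{\nu:V_\nu(-\eta\mathbf 1)<-1\}$. If $\tau W$ lies in this set and $F$ does not occur, then $Z_{\tau W}(-\eta\mathbf 1)<-1$.

By Lemma 4 and stationarity, $\liminf\tau^2\log p^\pm(0,u)\ge-c^\pm(1+3d\eta)^{d+2}$. Letting $\eta\downarrow0$ completes (1). Finally, (1) and (6.4) give $\mathbb P(E^+\cap E^-)+\mathbb P(F)=o(p^-(r,u))$, which proves (2). ∎

**Lemma 3.** *If $u\to\infty$ and both $r/u$ and $r'/u$ tend to $L\ge1$, then*
$$\limsup\frac{p^\pm(r,u)}{p^\pm(r',u)}\le\Big(1+\frac{3m_0}L\Big)^d.$$

*Proof.* Fix a large $k$. A cube of side $ku$ contains $\lfloor ku/(r+3m_0u)\rfloor^d$ cubes of side $r$ whose $m_0u$-neighborhoods are disjoint. By Proposition 1, the probability that $\pm Z$ exceeds $u$ on two given such cubes is at most $3\exp(-\frac32c^\pm u^{d+2})=o(p^\pm(r,u))$. Bonferroni's inequality and a union bound give
$$(1-o(1))\Big\lfloor\frac{ku}{r+3m_0u}\Big\rfloor^dp^\pm(r,u)\le p^\pm(ku,u)\le\Big\lceil\frac{ku}{r'}\Big\rceil^dp^\pm(r',u).$$
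Let $u\to\infty$ and then $k\to\infty$. ∎

### 6.3. Regularity of the tail

**Proposition 2.** *There is $C_1=C_1(d)$ such that if $u\to\infty$, both $r/u$ and $r'/u$ tend to $L\ge1$, and $t_u\to t\in\mathbb R$, then*
$$\limsup\bigg|\log\frac{p(r',u-t_u/\beta(u))}{p(r,u)}-t\bigg|\le\frac{C_1}L.$$

*Proof.* We prove the assertion for $p^\pm$, with $\beta^\pm=(d+2)c^\pm u^{d+1}$ in place of $\beta(u)$. This suffices by Proposition 1: if $c^+=c^-$ we add the two probabilities, and if $c^+>c^-$ then $p\sim p^-$. By monotonicity in the level, we may also assume $t_u=t\ne0$.

Fix the sign. Choose $H=H(d)$ with $H^2/2>2c^+$, and put $m_1=2d+8(H+1)$. For a large constant $A\ge m_1$, let
$$Q=[0,r]^d,\qquad R=[-Au,r+Au]^d,\qquad\phi(\delta)=\log\mathbb P\Big(\sup_Q\pm Z_{W\pm\delta1_R}>u\Big).$$
By the Cameron–Martin formula,
$$\phi(\delta)+\tfrac12\delta^2|R|=\log\mathbb E\Big[e^{\pm\delta W(R)};\ \sup_Q\pm Z>u\Big].\tag{6.5}$$
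The right side is a finite convex function of $\delta$.

**(Step 1: comparing a local shift with a change of level).** Write $D=\ell((a+b)/2-x)$. Let $Z^{(s)}$ be defined as $Z$, with drift $sD$ in place of $D$. Rescaling space gives
$$Z^{(s)}(\cdot)\overset d=s^{d/(d+2)}Z(s^{2/(d+2)}\,\cdot).\tag{6.6}$$
By Lemma 2, for large $u$ we have $\|W\|_{u,Q}\le Hu$ except with probability at most $\epsilon_u=\exp(-2c^+u^{d+2})$. Work on this event, and let $x\in Q$, $s\in[1/2,2]$ and $|\gamma|\le u$.

Consider the sup-inf with drift $sD$ and noise $W+\gamma1_R$. The choice $a=x-u\mathbf 1$ gives an inner infimum of at least $-sdu/2-(H+1)u$. For any $a<x$, the choice $b=x+u\mathbf 1$ bounds the inner infimum above by $s(du-\ell(x-a))/2+(H+1)u$. The supremum may therefore be restricted to
$$\ell(x-a)\le m_1u.$$

Such an $a$ lies in $R$, and $2D+m_1u\ge\ell(b-x)\ge0$ for every $b>x$. Let $w=|[a,b]\cap R|/|[a,b]|$. If $w<1$, then $b\notin R$, and so $\ell(b-x)>Au$. Hence in all cases
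$$0\le1-w\le\frac{2D+m_1u}{Au}.$$
Take $s=1-2\gamma/(Au)$, which lies in $[1/2,2]$. For $\gamma\ge0$ we obtain
$$sD+(1-m_1/A)\gamma\le D+\gamma w\le D+\gamma,$$
and therefore
$$Z^{(s)}+(1-m_1/A)\gamma\le Z_{W+\gamma1_R}\le Z+\gamma\quad\text{on }Q.$$
For $\gamma\le0$ both inequalities are reversed.

Now take $\gamma=\pm\delta$ with $|\delta|\le u$. By (6.6), up to an additive error $\epsilon_u$, the number $e^{\phi(\delta)}$ lies between
$$p^\pm(r,u-\delta)\quad\text{and}\quad p^\pm\Big(s^{2/(d+2)}r,\ s^{-d/(d+2)}\big(u-(1-m_1/A)\delta\big)\Big).$$
Put $r_1=r(1-|\delta|/u)$ and $r_2=r(1+|\delta|/u)$. Since $|s-1|=2|\delta|/(Au)$, there is $C_2=C_2(d)$ such that
$$p^\pm\Big(r_1,u-\delta+\frac{C_2|\delta|}A\Big)-\epsilon_u\le e^{\phi(\delta)}\le p^\pm\Big(r_2,u-\delta-\frac{C_2|\delta|}A\Big)+\epsilon_u.\tag{6.7}$$

**(Step 2: the slope of $\phi$).** Assume also that $A\ge2C_2$, and fix $\varepsilon>0$ with $(1+2\varepsilon)^{d+2}<2$. For $|\delta|=\varepsilon u$, Proposition 1(1) shows that $\epsilon_u$ is negligible in (6.7), and it gives
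$$\frac{\phi(\delta)-\phi(0)}{\delta\beta^\pm}=1+O(1/A)+O(\varepsilon)+o(1),$$
with implied constants depending only on $d$.

For $0<|\delta|\le\varepsilon u$, the difference quotient of the convex function (6.5) between $0$ and $\delta$ lies between its values for $\delta=-\varepsilon u$ and $\delta=\varepsilon u$. The quadratic term changes each of these quotients by at most $\varepsilon u|R|/2\le C\varepsilon(L+2A)^d\beta^\pm$. Letting $u\to\infty$ and then $\varepsilon\downarrow0$, we conclude that
$$\phi(\delta)-\phi(0)=\delta\beta^\pm\big(1+O(1/A)+o(1)\big)\quad\text{whenever }\delta=o(u).\tag{6.8}$$

**(Step 3: conclusion).** Choose $\delta$ with $\delta-C_2|\delta|/A=t/\beta^\pm$. Since $e^{\phi(0)}=p^\pm(r,u)$, (6.8) and the left inequality in (6.7) give
$$p^\pm(r_1,u-t/\beta^\pm)\le p^\pm(r,u)\exp\big(t+O(|t|/A)+o(1)\big).$$
Choosing $\delta+C_2|\delta|/A=t/\beta^\pm$ gives the reverse inequality with $r_2$ in place of $r_1$. By Lemma 3, replacing $r_1$ or $r_2$ with $r'$ changes the logarithm by at most $3dm_0/L+o(1)$. Letting $A\to\infty$ proves the claim with $C_1=3dm_0$. ∎

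### 6.4. Coupling the estimator with the limit field

From now on we condition on a design satisfying (2.1). All estimates are uniform over such designs. Put
$$\eta=(\log n)^{-2},\qquad H_n=(\log n)^{d+1},\qquad m=(\log n)^{d+3},\qquad\varepsilon_n=(d+1)\eta.$$
Divide $I$ into congruent rectangles, called *patches*, with sides of order $\omega^{1/2}$. On the patch with lower corner $z$, use local coordinates $y$ defined by
$$x=z+\rho y,\qquad\rho_k=\frac{\omega K(z)}{\partial_kf_0(z)}.$$
By (2.2),
$$\frac{\sigma(z)}{\sqrt{n\pi(z)\prod_k\rho_k}}=\omega K(z),\qquad\frac1{\prod_k\rho_k}=\omega^{-d}\,\frac{\pi(z)K^2(z)}{\sigma^2(z)}.\tag{6.9}$$
The set function $W_z(B)=W(z+\rho B)/\sqrt{\prod_k\rho_k}$ is again a standard white noise. Write
$$V_z=V^{\eta,m}_{W_z},\qquad\Delta_z(y)=\frac{\hat f_n(x)-f_0(x)}{\omega K(x)}.$$

**Proposition 3.** *The errors and $W$ can be constructed on one probability space so that, with probability tending to one,*
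$$V_z(y-\eta\mathbf 1)-\varepsilon_n\le\Delta_z(y)\le V_z(y)+\varepsilon_n\tag{6.10}$$
*at every point of every patch.*

*Proof.* In this proof, $\Lambda_n$ denotes a power of $\log n$ and $\gamma$ a positive constant. Both may change from line to line.

**(Step 1: a maximal inequality).** Let $t_n=n^{1/q}\log n$. Since $q>d+2$, we have $\omega t_n=O(n^{-\gamma})$. With probability tending to one, $\max_i|\xi_i|\le t_n$. Truncation at $t_n$ changes the mean of any partial sum by at most $Cnt_n^{1-q}\le Ct_n$. Rectangles pick out at most $(n+1)^{2d}$ subsets of the design. Bernstein's inequality therefore gives, with probability tending to one,
$$\Big|\sum_{X_i\in B}\xi_i\Big|\le C\big(\sqrt{N(B)\log n}+t_n\log n\big)\quad\text{for all rectangles }B.\tag{6.11}$$
If the $k$-th side of $B$ is at least $\eta\rho_k$ for every $k$, then $N(B)\ge c\eta^d\omega^{-2}$ by (2.1). The average error on such a $B$ is thus at most $\omega H_n$ in absolute value.

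**(Step 2: localizing the estimator).** Let $x$ lie in a patch or in its translate by $-\eta\rho$. Put $b_0=x+\eta\rho$ and
$$F_n(x)=\max_{a\le x}\ \min_{b\ge b_0}\ \bar Y_{[a,b]}.$$
All these blocks contain design points. Comparing the ranges of the corners gives
$$\hat f_n(x)\le F_n(x)\le\hat f_n(x+\eta\rho).\tag{6.12}$$
We claim that $F_n(x)$ is unchanged by the restrictions $a\ge x-m\rho$ and $b\le x+m\rho$. Put $m'=(\log n)^{d+2}$. The choice $a=x$ gives an inner minimum of at least $f_0(x)-\omega H_n$.

Suppose that $a_k<x_k-m'\rho_k$ for some $k$. On at least a third of the volume of $[a,b_0]$, the $k$-th coordinate is at most $x_k-m'\rho_k/2$. By (2.1), this part contains a fixed positive fraction of the design points of the block. By Assumption A, $f_0\le f_0(b_0)-cm'\omega$ there, while $f_0\le f_0(b_0)$ on the whole block. Hence
$$\bar Y_{[a,b_0]}\le f_0(b_0)-cm'\omega+\omega H_n<f_0(x)-\omega H_n.$$
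Such an $a$ is not a maximizer, with or without the restriction on $b$.

Now let $a\ge x-m'\rho$, and suppose that $b_k>x_k+m\rho_k$ for some $k$. Apply the same argument to the part of $[a,b]$ where the $k$-th coordinate is at least $x_k+m\rho_k/2$. Since $f_0(b_0)-f_0(a)\le Cm'\omega$, we get
$$\bar Y_{[a,b]}\ge f_0(a)+cm\omega-\omega H_n>f_0(b_0)+\omega H_n\ge\bar Y_{[a,b_0]}.$$
Such a $b$ is not a minimizer, which proves the claim. Call the remaining blocks *local*.

**(Step 3: Gaussian approximation).** Divide $[0,1]^d$ into disjoint cubic cells of side $h=1/\lfloor n^{\kappa'}/\omega\rfloor$, with $\kappa'\in(0,\kappa]$ chosen below. List the observations cell by cell and apply Lemma 5. By Markov's inequality, with probability tending to one, $|\sum_{X_i\in\Gamma}(\xi_i-\zeta_i)|\le2t_n$ for every cell $\Gamma$.

The cell sums of the $\zeta_i$ are independent centered normal variables. On an extension of the probability space, we may therefore choose $W$ so that for all cells $\Gamma\subset U$,
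$$\sum_{X_i\in\Gamma}\zeta_i=s_\Gamma\frac{W(\Gamma)}{\sqrt{|\Gamma|}},\qquad s_\Gamma^2=\sum_{X_i\in\Gamma}\sigma^2(X_i).$$
By Lemma 2 and a union bound, with probability tending to one,
$$\sup_{B\subset G}|W(B)|\le C\sqrt{|G|\log n}\quad\text{for every rectangle }G\text{ made of cells.}\tag{6.13}$$

For cells within distance $C\omega^{1/2}$ of $z$, (2.1) and Hölder continuity give $s_\Gamma^2=n\pi(z)\sigma^2(z)|\Gamma|(1+O(n^{-\gamma}))$, with an exponent that does not depend on $\kappa'$. Since $n|\Gamma|\le\omega^{-2}$, for large $n$ we have
$$\Big|\sum_{X_i\in\Gamma}\xi_i-\sigma(z)\sqrt{n\pi(z)}\,W(\Gamma)\Big|\le n^{-\gamma_0}/\omega,$$
where $\gamma_0>0$ does not depend on $\kappa'$. Choose $\kappa'=\min(\kappa,\gamma_0/(2d))$.

A local block $B$ contains at most $n^{d\kappa'}\Lambda_n$ whole cells. The rest of $B$ consists of at most $2d$ disjoint rectangles. Each lies in a rectangle $G$ made of cells with $|G|\le n^{-\kappa'}\omega^d\Lambda_n$ and $N(G)\le Cn|G|$. Summing over the whole cells, and applying (6.11) and (6.13) to the rest, gives
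$$\sum_{X_i\in B}\xi_i=\sigma(z)\sqrt{n\pi(z)}\,W(B)+O(n^{-\gamma}/\omega).\tag{6.14}$$

**(Step 4: conclusion).** For a local block $B$, we have
$$N(B)=n\pi(z)|B|(1+O(n^{-\gamma}))\ge\omega^{-2}/\Lambda_n,\qquad\sqrt n\,|W(B)|\le\Lambda_n/\omega.$$
The whole cells in $B$ have equal counts up to a factor $1+O(n^{-\gamma})$, and the rest of $B$ holds a fraction $O(n^{-\gamma})$ of its points. The mean of the design points in $B$ is therefore within $O(n^{-\gamma}\omega)$ of the center of $B$.

Write $x=z+\rho y$ and $B=z+\rho[a,b]$. Taylor's formula, (6.9) and (6.14) give, uniformly,
$$\frac{\bar Y_B-f_0(x)}{\omega K(z)}=\ell\Big(\frac{a+b}2-y\Big)+\frac{W_z([a,b])}{|[a,b]|}+O(n^{-\gamma}).$$
By Step 2, $(F_n(x)-f_0(x))/(\omega K(z))=V_z(y)+O(n^{-\gamma})$. We also have
$$|V_z(y)|\le\Lambda_n,\qquad\frac{K(x)}{K(z)}=1+O(n^{-\gamma}),\qquad\frac{f_0(x)-f_0(x-\eta\rho)}{\omega K(z)}=d\eta+O(n^{-\gamma}).$$
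Now (6.10) follows from (6.12). ∎

### 6.5. Poisson approximation

Define $u_*$ by $c_du_*^{d+2}=d\log(1/\omega)$. Then
$$u_*=\Big(\frac{d\log n}{(d+2)c_d}\Big)^{1/(d+2)},\qquad u_*\beta(u_*)=d\log n,\qquad\varepsilon_n\beta(u_*)\to0.\tag{6.15}$$

**Proposition 4.** *Fix $L\ge1$, put $r=Lu_*$, and let $u=u_n$ satisfy $u/u_*\to1$. With $\lambda_n=J\omega^{-d}r^{-d}p(r,u)$,*
$$\limsup_{n\to\infty}\big|\mathbb P(M_n\le u)-e^{-\lambda_n}\big|\le C/L,$$
*where $C$ depends only on $d$.*

*Proof.* In the local coordinates of a patch, consider cubes
$$Q=[y_0,y_0+r\mathbf 1],\qquad Q_{\rm in}=[y_0+\eta\mathbf 1,y_0+r\mathbf 1],\qquad Q_{\rm out}=[y_0,y_0+(r+\eta)\mathbf 1],$$
and put $T_Q=\sup_Q|V_z|$. The law of $T_Q$ does not depend on $z$ or $y_0$. By Lemma 2, $\|W_z\|_{\eta,Q}\le H_n$ except with probability at most $n^{-3}$. On this event, Lemma 1 gives
$$\sup_{Q_{\rm in}}|Z_{W_z}|-d\eta\le T_Q\le\sup_{Q_{\rm out}}|Z_{W_z}|+d\eta.\tag{6.16}$$
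Proposition 1 gives $p(r,u)=\omega^{d+o(1)}$. Thus Proposition 2 with $t=0$ and (6.15) imply
$$\mathbb P(T_Q>u\pm\varepsilon_n)=p(r,u)\exp\big(O(1/L)+o(1)\big).\tag{6.17}$$

In local coordinates the patches have sides of order $\omega^{-1/2}$. By (6.9), their total volume is $(J+o(1))\omega^{-d}$. The variable $T_Q$ is determined by $W$ on a set of diameter $O(m\omega)$. Call two cubes neighbors if these sets intersect. In both families of cubes below, the number of neighbors of any cube is at most a power of $\log n$.

**(Step 1: covering).** Cover each patch by a grid of cubes $Q_{\rm in}$. This takes $(J+o(1))\omega^{-d}r^{-d}$ cubes in total. If $T_Q\le u-\varepsilon_n$ for all of them, then (6.10) gives $M_n\le u$. By Lemma 6(1) and (6.17),
$$\mathbb P(M_n\le u)\ge\exp\big(-\lambda_ne^{C/L+o(1)}\big)-o(1).$$

**(Step 2: packing).** In each patch, place a grid of cubes $Q_{\rm out}$ whose $m_0u$-neighborhoods are disjoint and lie in the interior of the patch. This can be done with $(J+o(1))\omega^{-d}(r+2m_0u)^{-d}$ cubes in total. If $T_Q>u+\varepsilon_n$ for one of them, then (6.10) gives $M_n>u$.

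By (6.16) and Proposition 1(3), the probability that this happens for two given cubes is at most
$$4\exp(-\tfrac32c_du^{d+2})+2\exp(-2c^+u^{d+2})+2n^{-3}\le\omega^{3d/2+o(1)}.$$
This also holds for cubes in different patches, since their events $E^\pm$ depend on $W$ on disjoint sets. The error term in Lemma 6(2) is therefore at most $\omega^{d/2+o(1)}$. With (6.17), we obtain
$$\mathbb P(M_n\le u)\le\exp\big(-\lambda_ne^{-C/L+o(1)}\big)+o(1).$$

The claim follows from the inequality $|\exp(-\lambda e^s)-\exp(-\lambda)|\le|s|$, valid for all $\lambda\ge0$. ∎

### 6.6. Completion of the proof of Theorem 1

Fix $L\ge1$, and put $r=Lu_*$ and $\beta_*=\beta(u_*)$. Define
$$u_{n,L}=\inf\{u>0:\ \omega^{-d}r^{-d}p(r,u)\le1\}.$$
This number does not depend on the regression model, and $u_{n,L}/u_*\to1$ by Proposition 1. The function $u\mapsto\omega^{-d}r^{-d}p(r,u)$ exceeds one to the left of $u_{n,L}$ and is at most one to the right. Proposition 2, first with $t=0$ and then with general $t$, gives
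$$\omega^{-d}r^{-d}p(r,u_{n,L}+t/\beta_*)=\exp\big(-t+O(1/L)+o(1)\big).$$
By Proposition 4, for every $t$,
$$\limsup_{n\to\infty}\big|\mathbb P\big(\beta_*(M_n-u_{n,L})\le t\big)-\exp(-Je^{-t})\big|\le C/L.$$
The estimates are uniform over designs satisfying (2.1), so this also holds unconditionally.

Apply this to the given model and to the reference model. By a diagonal argument over rational $t$, we can let $L=L_n\to\infty$ so slowly that $\tilde u_n=u_{n,L_n}$ satisfies $\tilde u_n/u_*\to1$ and, for all $t$,
$$\mathbb P\big(\beta_*(M_n-\tilde u_n)\le t\big)\to\exp(-Je^{-t}),\qquad\mathbb P\big(\beta_*(M_n^0-\tilde u_n)\le t\big)\to\exp(-2^{-d}e^{-t}).$$
The second limit and the definition of $\mu_n$ imply $\beta_*(\mu_n-\tilde u_n)\to0$. In particular $\mu_n/u_*\to1$, and $\beta_*\mu_n/(d\log n)\to1$ by (6.15). The first limit now gives the theorem. ∎

## 7. Proof of Theorem 2

The expression in braces in (2.3), at $x=0$ and $\nu=g$, is the average of $\ell+g$ over $[a,b]$. For $\tilde g(y)=-g(-y)$, reflection gives
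$$-Z_{\tilde g}(0)=\inf_{b>0}\ \sup_{a<0}\ \frac1{|[a,b]|}\int_{[a,b]}(\ell+g)\ \ge\ Z_g(0).\tag{7.1}$$
Hence $c^-\le c^+$.

**(Step 1: lower bounds).** By (7.1) and the dilation used for (6.2), it suffices to bound $\|g\|_2$ from below when the inf-sup in (7.1) is strictly greater than one. In that case, for each $b>0$ there is $a(b)<0$ with
$$\int_{[a(b),b]}g>\int_{[a(b),b]}(1-\ell).\tag{7.2}$$
Taking the first suitable point in an enumeration of the rational points makes $a(\cdot)$ measurable.

For $b=\frac2{d+2}\mathbf 1$, the block has volume at least $(2/(d+2))^d$, and the average of $1-\ell$ over it is at least $2/(d+2)$. The Cauchy–Schwarz inequality gives $\|g\|_2^2\ge(2/(d+2))^{d+2}$. This is the general lower bound.

Now let $d\le2$. For $0<t<1$, put $b_t=t$ if $d=1$ and $b_t=(t,1-t)$ if $d=2$. Define
$$B_t=[a(b_t),b_t],\qquad\psi=\int_0^11_{B_t}\,dt.$$
On $B_t$ the function $1-\ell$ is nonnegative and has average at least $1/2$. Thus (7.2) gives $|B_t|\le4\|g\|_2^2$, so $\psi\in L^2$ and Fubini's theorem applies. From the definition of $b_t$,
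$$0\le\psi(y)\le\Big(1-\sum_k(y_k)_+\Big)_+,$$
with equality on the right when $y\ge0$. In particular, $\psi\le1-\ell$ wherever $\psi>0$. Integrating (7.2) over $t$ yields
$$\|g\|_2\|\psi\|_2\ge\int g\psi\ge\int(1-\ell)\psi\ge\|\psi\|_2^2.$$
Let $g_0=(1-\ell)_+1_{[0,\infty)^d}$. In every dimension,
$$\|g_0\|_2^2=\int_0^1(1-s)^2\frac{s^{d-1}}{(d-1)!}\,ds=\frac2{(d+2)!}.$$
Since $\psi\ge g_0$, we conclude that $c^-\ge1/(d+2)!$ for $d\le2$.

**(Step 2: upper bounds).** Suppose that
$$\int_{[0,b]}(g+\ell-1)\ge0\quad\text{for all }b>0.\tag{7.3}$$
Taking $a=0$ shows that $V_g^{\eta,\infty}(0)\ge1$, so $Z_g(\eta\mathbf 1)\ge1-d\eta$ by (6.1). Using (6.2) and letting $\eta\downarrow0$ gives $c^+\le\frac12\|g\|_2^2$. The function $g_0$ satisfies (7.3), and hence $c^+\le1/(d+2)!$.

Let $d\ge3$. Choose a nonzero smooth function $\Psi\ge0$ with compact support in $(0,\infty)^d$. Let $\bar\Psi$ be the density of the image of $\Psi(y)\,dy$ under $\ell$. The derivative $\bar\Psi^{(d-2)}$ is compactly supported in $(0,\infty)$, is not identically zero, and has integral zero. It is therefore negative somewhere. After dilating $\Psi$, we may assume $\bar\Psi^{(d-2)}(1)<0$.

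Put $\chi=\partial_1\cdots\partial_d\Psi$. Since $\int_{[0,b]}\chi=\Psi(b)\ge0$, the function $g_0+\varepsilon\chi$ satisfies (7.3) for every $\varepsilon>0$. Integration by parts shows that the image of $\chi(y)\,dy$ under $\ell$ has density $\bar\Psi^{(d)}$, so
$$\int g_0\chi=\int_0^1(1-s)\bar\Psi^{(d)}(s)\,ds=\bar\Psi^{(d-2)}(1)<0.$$
Hence $\|g_0+\varepsilon\chi\|_2<\|g_0\|_2$ for small $\varepsilon$, and $c^+<1/(d+2)!$. ∎

## 8. Remaining proofs

### 8.1. Proofs of Lemmas 1 and 2

*Proof of Lemma 1.* Passing from $Z_\nu(x)$ to $V_\nu^{\eta,\infty}(x)$ enlarges the range of $a$ and shrinks the range of $b$. So does passing from $V_\nu^{\eta,\infty}(x)$ to $Z_\nu(x+\eta\mathbf 1)+d\eta$. The expression being optimized is the same in all three, which proves (6.1).

For the second claim, translate a given point of $Q$ to the origin. If $b_k>m$ for some $k$, then $\ell(b)>d\eta+4H$. For every $a$, the value at $(a,b)$ then exceeds the value at $(a,\eta\mathbf 1)$, so such $b$ can be discarded. If $a_k<-m$ for some $k$, the value at $(a,\eta\mathbf 1)$ is less than $d\eta/2-H$. The inner infimum for $a=0$ is at least $d\eta/2-H$, so such $a$ can also be discarded. ∎

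*Proof of Lemma 2.* By scaling each coordinate, $|G|^{-1/2}\sup_{B\subset G}|W(B)|$ has the same law for all $G$. Its mean is finite because the Brownian sheet is a continuous Gaussian process. Borell's inequality states that the supremum of a bounded centered Gaussian process with variances at most one exceeds its mean by $t$ with probability at most $e^{-t^2/2}$ [GN16, Section 2.5]. This gives the second bound.

For the first bound, scaling and a union bound reduce the claim to $\eta=1$ and $Q=[0,1]^d$. For $j\in\{0,1,\dots\}^d$, consider the rectangles meeting $Q$ whose $k$-th side lies in $[2^{j_k},2^{j_k+1})$ for each $k$. They have volume at least $2^{\ell(j)}$ and lie in $\prod_k[-2^{j_k+2},2^{j_k+2}]$. Hence
$$\mathbb E\|W\|_{1,Q}\le C\sum_j2^{-\ell(j)/2}<\infty.$$
Each $W(B)/|B|$ has variance at most one, so Borell's inequality applies again. ∎

### 8.2. Proof of Corollary 1

By Theorem 1, the quantile functions of $d\log n\,(M_n^0/\mu_n-1)$ converge locally uniformly on $(0,1)$. Thus $d\log n\,(\hat u_n/\mu_n-1)\to t_\alpha$ in probability, where
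$$\exp(-2^{-d}e^{-t_\alpha})=(1-\alpha)^{2^{-d}/J},\quad\text{that is,}\quad\exp(-Je^{-t_\alpha})=1-\alpha.$$
Replacing $K$ by $\hat K$ multiplies $M_n$ by $1+o_{\mathbb P}(1/\log n)$. The coverage statement follows from Theorem 1 and Slutsky's lemma.

It remains to show that each estimator in (3.1) has uniform error $O_{\mathbb P}(n^{-\gamma})$ on $I$ for some $\gamma>0$. For $\hat\pi$ this follows from (2.1) and Hölder continuity. Theorem 1, applied to a slightly larger rectangle, gives $\sup|\hat f_n-f_0|=O_{\mathbb P}(\omega\log n)$ there. Together with Assumption A, this handles the difference quotients.

For $\hat\sigma^2$, recall that $\max_i|\xi_i|\le t_n\le\omega^{-1}$ with probability tending to one. The variables $\xi_i^21\{|\xi_i|\le t_n\}$ have means $\sigma^2(X_i)+O(t_n^{2-q})$ and variances at most $Ct_n^2$. Moreover, $N(B_x)\asymp\omega^{-2-d/2}$. By Bernstein's inequality and a union bound, the average of $\xi_i^2$ over $B_x$ is $\sigma^2(x)+O_{\mathbb P}(n^{-\gamma})$ uniformly in $x$. By the Cauchy–Schwarz inequality, replacing errors with residuals changes this average by $O_{\mathbb P}(\omega\log n)$. ∎

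### 8.3. Proof of Remark 1(2)

Choose $\max(q,2)<q_1<q_2<d+2$. Take $f_0=\ell$, a balanced lattice, and i.i.d. centered errors that are bounded below and satisfy $\mathbb P(\xi_1>t)\asymp t^{-q_1}$ as $t\to\infty$. With probability tending to one, some $X_i\in I$ has $\xi_i\ge n^{1/q_2}$.

By the one-sided Bernstein inequality and a union bound, with probability tending to one,
$$\sum_{X_j\in B,\ j\ne i}\xi_j\ge-C\big(\sqrt{N(B)\log n}+\log n\big)$$
for all $i$ and all rectangles $B$. Take $a=X_i-\omega\mathbf 1$. If $b\ge X_i$ and $[a,b]$ has longest side $s$, then
$$\bar Y_{[a,b]}-f_0(X_i)\ge s/2+c\,n^{1/q_2-1}s^{-d}-C\omega\sqrt{\log n}.$$
Minimizing over $s$ gives
$$\hat f_n(X_i)-f_0(X_i)\ge c\,n^{-(1-1/q_2)/(d+1)}-C\omega\sqrt{\log n}.$$
Since $(1-1/q_2)/(d+1)<1/(d+2)$, this exceeds $\omega$ by a positive power of $n$. ∎

## 9. Auxiliary lemmas

**Lemma 4** (Schilder's theorem for Gaussian measures; [DS89, Section 3.4]). *Regard white noise on a compact cube as the continuous function $(a,b)\mapsto W([a,b])$, with the topology of uniform convergence. For a closed set $\mathcal C$ and an open set $\mathcal O$,*
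$$\limsup_{\tau\downarrow0}\tau^2\log\mathbb P(\tau W\in\mathcal C)\le-\inf_{g\in\mathcal C}\tfrac12\|g\|_2^2,\qquad\liminf_{\tau\downarrow0}\tau^2\log\mathbb P(\tau W\in\mathcal O)\ge-\inf_{g\in\mathcal O}\tfrac12\|g\|_2^2,$$
*where $g$ ranges over square integrable functions on the cube.*

**Lemma 5** ([Sak85]). *Let $q>2$, and let $\xi_1,\dots,\xi_n$ be independent and centered with finite $q$-th moments. They can be constructed together with independent variables $\zeta_i\sim\mathcal N(0,\mathbb E\xi_i^2)$ so that*
$$\mathbb E\max_{k\le n}\Big|\sum_{i\le k}(\xi_i-\zeta_i)\Big|^q\le C_q\sum_{i\le n}\mathbb E|\xi_i|^q.$$

**Lemma 6.** *Consider $k$ events of common probability $p_0$, indexed by the vertices of a graph of maximal degree $D$. Suppose that each event is independent of the family of all other events that are not its neighbors. Let $P_0$ be the probability that none of the events occurs.*

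1. (Lovász local lemma; [AS16, Lemma 5.1.1].) *If $x\in[0,1)$ and $p_0\le x(1-x)^D$, then $P_0\ge(1-x)^k$. In particular, $P_0\ge\exp(-(1+o(1))kp_0)$ as $(D+1)p_0\to0$.*
2. (Chen–Stein bound; [AGG89, Theorem 1].) *If any two neighboring events occur together with probability at most $p_1$, then $|P_0-e^{-kp_0}|\le k(D+1)p_0^2+kDp_1$.*
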